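\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,natbib}
\usepackage{algorithm,algorithmic}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\TV}{\operatorname{TV}}

\title{Network Flow Certificates for Constant-Competitive\\ Online Machine Minimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider jobs with hard deadlines that arrive online and must be scheduled,
with preemption and migration, on as few machines as possible. Constant
competitive ratios are known when the time windows are nested or similarly
ordered. For arbitrary overlapping windows, the best ratio we know of is
$O(\log\log m)$, where $m$ is the offline optimum. We give a deterministic
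algorithm with a constant ratio, which answers a question of Phillips, Stein,
Torng and Wein from 1997. We view the windows as overlapping groups that send
their laxity through a network, and turn any overload of the algorithm into a cut
of this network. The cost of the overlaps is controlled by the total variation of
the cut. The analysis also covers instances that do not fit on $m$ machines: the
work done in excess of $O(m)$ machines is within a constant factor of the least
work that any schedule does in excess of $m$ machines.
\end{abstract}

\noindent\textbf{Keywords:} online scheduling, machine minimization, competitive
analysis, overlapping groups, network flow optimization.

\section{Introduction}
Scheduling with hard deadlines is a basic task in real-time systems. Each job has
a time window and a processing time. It may be interrupted and resumed on any
machine, but it cannot use two machines at once. When all jobs are known in
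advance, the least number of machines is found by maximum flow computations
\citep{horn}.

When jobs are revealed at their release dates, extra machines are necessary
\citep{dertouzos,phillips}. \citet{phillips} asked whether a constant factor more
is enough. After almost twenty years, \citet{chen} obtained the ratio
$O(\log m)$, which was improved to $O(\log m/\log\log m)$ by \citet{azar} and to
$O(\log\log m)$ by \citet{im}. To our knowledge, the question has remained open.
The obstacle is the overlap between windows, since a constant ratio is known when
they form a hierarchy \citep{chen}.

The same obstacle arises in structured sparsity. \citet{mairal} passed from
hierarchical to overlapping groups of variables by letting each group send a
budget to its variables through a network, and by reasoning on the cuts of that
network. Scheduling has a similar structure, with windows as groups and laxities as budgets. Our
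contributions are the following:
\begin{itemize}
\item We give a deterministic $4040$-competitive algorithm for online machine
minimization (Corollary~\ref{cor:main}). This is the main result.
\item We prove a stronger guarantee that needs no feasibility assumption. Given
$m$, the algorithm meets all deadlines, and its work in excess of $1010m$
machines is at most $12$ times the optimal work in excess of $m$ machines
(Theorem~\ref{thm:main}).
\item We obtain the same constant ratio for jobs that can each use a bounded,
job-dependent number of machines in parallel (Corollary~\ref{cor:parallel}).
\end{itemize}
We have not tried to optimize the constants.

\subsection{Notation}
An instance is a finite set of $N$ jobs. Job $j$ has a window $I_j=[r_j,d_j)$, a
processing time $0<p_j\le d_j-r_j$, and a \emph{laxity} $\ell_j=d_j-r_j-p_j$. It
is \emph{alive} at every time of $I_j$, even if it has been completed. Jobs are
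ordered from oldest to youngest by release date, with ties broken in a fixed way.
For a set of jobs $S$, we write $\ell(S)=\sum_{j\in S}\ell_j$, and $a_S(t)$ is the
number of jobs of $S$ alive at $t$. We denote by $|T|$ the measure of a set of
times $T$, and by $|S|$ the cardinality of a set of jobs. A \emph{step function}
is right-continuous and piecewise constant with finitely many jumps. Its total
variation $\TV(\cdot)$ is the sum of the absolute values of its jumps. Finally,
$(y)_+=\max(y,0)$.

Section~\ref{sec:model} describes the problem and earlier work.
Section~\ref{sec:tight} treats jobs with small laxity, which are the difficult
ones, and Section~\ref{sec:all} treats general instances. Applications follow in
Section~\ref{sec:app}, and Section~\ref{sec:ccl} concludes. The longer proofs are
in the appendices.

\section{Online Scheduling Models}\label{sec:model}
A \emph{schedule} gives each job a rate $x_j(t)\in[0,1]$, which vanishes outside
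$I_j$ and has integral $p_j$. Its \emph{load} is $L(t)=\sum_jx_j(t)$. We compare
online algorithms with the optimal \emph{overflow}
\begin{equation}\label{eq:phi}
\Phi(m)=\min_{\text{schedules}}\int\big(L(t)-m\big)_+\,dt .
\end{equation}
The offline optimum $m^\star$ is the least integer $m$ with $\Phi(m)=0$. An online
algorithm learns $(p_j,d_j)$ at time $r_j$. It is $\rho$-competitive if it meets
all deadlines with load at most $\rho m^\star$. The rates of our algorithm are
step functions with values in $\{0,1\}$, so its load is the number of busy
machines.

\subsection{Approaches for Structured Instances}
\citet{chen} obtained constant ratios in three cases:
\begin{itemize}
\item \emph{laminar} instances, where any two windows are nested or disjoint;
\item \emph{agreeable} instances, where release dates and deadlines are in the
same order;
\item instances where every $p_j/|I_j|$ is at most a constant smaller than one.
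Here the earliest-deadline-first rule (EDF) suffices.
\end{itemize}

\subsection{Methods Proposed for General Instances}
\citet{phillips} showed that running the jobs of least remaining laxity has a
ratio logarithmic in $\max_jp_j/\min_jp_j$, and that no algorithm has a ratio
below $5/4$.

The closest work to ours is that of \citet{chen}. They divide the laxity of a job
into $O(m\log m)$ budgets and scan the jobs from youngest to oldest. A waiting
job is charged to the budget indexed by the number of running jobs found before
it. A failure yields a set of times that is covered by many windows, and a
logarithm is lost in turning this set into a lower bound on $m$. \citet{azar} and
\citet{im} improve the ratio by partitioning the jobs according to $\ell_j/|I_j|$.
Each part receives its own machines, so their ratios grow with the number of
parts.

From \citet{chen} we take the budgets indexed by a number of running jobs, the
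enlargement of a set of times, the separate treatment of jobs with large laxity,
and the doubling argument for unknown $m$. What is new is the scan by
\emph{absolute} laxity, the rule used among jobs of similar laxity, and the total
variation argument of Section~\ref{sec:cert}.

\section{Scheduling Tight Jobs with Network Flow Certificates}\label{sec:tight}
We fix an integer $m\ge1$, write $\Phi=\Phi(m)$, and distinguish three kinds of
jobs:
\begin{itemize}
\item \emph{rigid} jobs, with $\ell_j=0$;
\item \emph{tight} jobs, with $0<\ell_j<\frac23|I_j|$;
\item \emph{loose} jobs, with $p_j\le\frac13|I_j|$.
\end{itemize}
This section deals with the tight jobs. We first describe what a lower bound on
$\Phi$ looks like, and then design an algorithm whose overloads produce one.

\subsection{Graph Model}
It is convenient to describe a schedule by the times at which jobs wait. Release
dates and deadlines cut the time axis into finitely many \emph{slots}.

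\begin{definition}[Waiting Graph]
The waiting graph has a source, a sink, one vertex per job and one per slot. Its
arcs are as follows:
\begin{enumerate}
\item an arc of capacity $\ell_j$ from the source to each job $j$;
\item an arc of capacity $|\sigma|$ from each job $j$ to each slot
$\sigma\subseteq I_j$;
\item an uncapacitated arc from each slot $\sigma$ to the sink. A flow $\xi$ on
it costs $\big((a_\sigma-m)|\sigma|-\xi\big)_+$, where $a_\sigma$ jobs are alive
in $\sigma$.
\end{enumerate}
\end{definition}
The least cost of a flow is $\Phi$. This graph is the complement of the one of
\citet{horn}, where the flow represents processing. Apart from the capacities in
item 2 and the shape of the cost, it is the canonical graph of \citet{mairal} for
the groups $I_j$ and the weights $\ell_j$.

To make the connection precise, let
$\Omega_S(z)=\sum_{j\in S}\ell_j\sup_{I_j}|z|$ be the sum of $\ell_\infty$-norms
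over the windows of $S$. If $\Phi=0$, the waiting times of the jobs of $S$ form a
flow that covers $(a_S-m)_+$. By the flow description of the dual norm in
\citet{mairal}, this gives $\Omega_S^*\big((a_S-m)_+\big)\le1$. Testing against
the indicator of a set $T$ gives the inequality of the cut $(S,T)$, which is also
the lower bound used by \citet{chen}. We state it for any value of $\Phi$.

\begin{lemma}[Cut inequality]\label{lem:cut}
For every set of jobs $S$ and every bounded measurable set $T$,
\[
\sum_{j\in S}\big(|T\cap I_j|-\ell_j\big)_+\le m|T|+\Phi .
\]
\end{lemma}
\begin{proof}
In any schedule, $\int_{I_j}(1-x_j)=\ell_j$, so
$\int_Tx_j\ge(|T\cap I_j|-\ell_j)_+$. Summing over $j$, the left-hand side is at
most $\int_TL\le m|T|+\int(L-m)_+$.
\end{proof}

For tight jobs, the weight of the laxities in this inequality can be made very
small at the price of a constant factor on $m$. This is proved in
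Appendix~\ref{app:cut}.

\begin{lemma}[Cut inequality for tight jobs]\label{lem:tightcut}
For every set $S$ of tight jobs and every finite union $T$ of bounded intervals,
\[
\sum_{j\in S}|T\cap I_j|\le 67\,m|T|+4\Phi+\frac{\ell(S)}{40000}.
\]
\end{lemma}

It is therefore enough to find a cut $(S,T)$ in which $T$ is covered
$\Omega(\mu)$ times and $\ell(S)=O(\mu|T|)$, for $\mu$ a large multiple of $m$.
Only the \emph{total} laxity of $S$ matters, so one job of the cut can pay for
another.

\subsection{Computation of the Schedule}
Let $\mu=1000m$. A tight job $j$ has \emph{class} $c\in\mathbb Z$ if
$65^c\le\ell_j<65^{c+1}$. The \emph{budget} of class $c$ is
\[
b_c=\frac{65^c}{2\mu}.
\]
At each time $t$, Algorithm~\ref{alg:tight} \emph{marks} some alive jobs. Let
$H_c(t)$ be the number of marked jobs of class at most $c$, and let $H(t)$ be the
total number of marked jobs. For a job $j$ of class $c$ and an integer $h\ge0$, we
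define the counter
\[
u_j(h,t)=\big|\{t'\in[r_j,t):H_c(t')=h\}\big| ,
\]
and we say that $j$ is \emph{saturated at level $h$} once $u_j(h,t)\ge b_c$. The
\emph{overload set} is $B=\{t:H(t)\ge\mu\}$.

\begin{algorithm}[htbp]
\caption{Decision for the tight jobs at time $t$.}\label{alg:tight}
\begin{algorithmic}[1]
\STATE Unmark all jobs and set $h\leftarrow0$.
\FOR{each class $c$ with an alive job, in increasing order}
\STATE Let $j_1,j_2,\dots$ be its alive jobs from oldest to youngest, and set
$i\leftarrow1$.
\WHILE{$j_i$ exists and is saturated at level $h$}
\STATE Mark $j_i$; \ $h\leftarrow h+1$; \ $i\leftarrow i+1$.
\ENDWHILE
\ENDFOR
\IF{$h<\mu$}
\STATE Run the marked jobs.
\ELSE
\STATE Run the alive jobs $j$ with $|B\cap[r_j,t)|\ge\ell_j/2$.
\ENDIF
\end{algorithmic}
\end{algorithm}

Running a completed job means doing nothing. The marks depend only on the windows
and the counters, and not on lines 8--12. Informally, a job spreads half of its
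laxity evenly over the levels $0,\dots,\mu-1$ and keeps the other half for the
overload set.

Write $n_c=H_c-H_{c-1}$. The analysis uses two properties of the marks:
\begin{itemize}
\item \textbf{(P1)} For $1\le i\le n_c(t)$, the $i$-th oldest alive job of class
$c$ is saturated at level $H_{c-1}(t)+i-1$. This is the test on line 4.
\item \textbf{(P2)} An alive unmarked job $j$ of class $c$ has
$u_j(H_c(t),t)<b_c$. Indeed, this holds for the job at which the inner loop
stopped, and a younger job of the same class has counters that are no larger.
\end{itemize}
Property (P2) implies that all deadlines are met (Appendix~\ref{app:correct}).

\subsection{Computation of a Cut}\label{sec:cert}
The next proposition is the heart of the paper. It is proved in
Appendix~\ref{app:cert}.

\begin{proposition}[Overloads yield cuts]\label{prop:cert}
There is a set $S$ of tight jobs such that $T=\{t:a_S(t)\ge\mu/8\}$ satisfies
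\[
B\subseteq T\qquad\text{and}\qquad\ell(S)\le520\,\mu|T| .
\]
\end{proposition}

The intuition is as follows. We visit the classes from the largest laxity down,
and replace their marks by selected windows, each worth eight marks. We keep
track of a threshold $g(t)$, equal to $\mu$ minus eight times the number of
selected windows containing $t$. We also keep track of the set of times at which
the remaining marks reach $g$. This set starts as $B$ and ends as $T$.

Suppose that a time $t$ needs about $q$ windows of class $c$ to stay in the set.
By (P1), $H_c$ has spent a total time $qb_c$ at levels somewhat below $g(t)$,
during an interval $J$ covered by $q$ windows of the class. There are two cases:
\begin{itemize}
\item The threshold $g$ is nearly constant on $J$. Then those earlier times are
new to the set, and their measure pays for the $q$ windows.
\item The threshold varies by at least $q$ on $J$. Then $\Omega(q)$ previously
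selected windows begin or end in $J$. They have larger laxities, and they pay
instead.
\end{itemize}
The second case is where overlaps enter. Each endpoint pays for a bounded number
of windows in each lower class, and laxities decrease geometrically with the
class. The total charge is therefore a convergent series.

Combining Proposition~\ref{prop:cert} with Lemma~\ref{lem:tightcut} gives the
guarantee for tight jobs.

\begin{proposition}[Overflow of Algorithm~\ref{alg:tight}]\label{prop:tight}
The load $L_{\rm tight}$ of Algorithm~\ref{alg:tight} satisfies
$\int(L_{\rm tight}-1000m)_+\le10\,\Phi$.
\end{proposition}
\begin{proof}
Let $(S,T)$ be given by Proposition~\ref{prop:cert}. Then
$\sum_{j\in S}|T\cap I_j|\ge125m|T|$ and $\ell(S)/40000\le13m|T|$.
Lemma~\ref{lem:tightcut} gives $45m|T|\le4\Phi$, hence $m|B|\le\frac4{45}\Phi$.

Outside $B$, the load is below $\mu$. During $B$, only jobs of
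$S'=\{j\text{ tight}:|B\cap I_j|\ge\ell_j/2\}$ are run. The overflow is thus at
most $X=\sum_{j\in S'}|B\cap I_j|$. Since $\ell(S')\le2X$,
Lemma~\ref{lem:tightcut} applied to $(S',B)$ gives
\[
\Big(1-\frac1{20000}\Big)X\le67m|B|+4\Phi\le\frac{448}{45}\,\Phi ,
\]
and therefore $X\le10\Phi$.
\end{proof}

\section{Scheduling General Instances}\label{sec:all}
We call a set of jobs \emph{$k$-sparse} if, for every interval $K$, its jobs with
$I_j\subseteq K$ have total processing time at most $k|K|$. The complete algorithm
uses separate machines for the three kinds of jobs:
\begin{enumerate}
\item A rigid job is run throughout its window.
\item The tight jobs are scheduled by Algorithm~\ref{alg:tight}.
\item A loose job is \emph{accepted} on arrival if, together with the loose jobs
accepted so far, it forms a $3m$-sparse set. Accepted jobs are scheduled by EDF on
$9m$ machines. A rejected job is run at once on a machine of its own.
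\end{enumerate}
The next lemma is proved in Appendix~\ref{app:loose}.

\begin{lemma}[Loose jobs]\label{lem:loose}
All accepted jobs meet their deadlines, and the rejected jobs have total
processing time at most $\Phi$.
\end{lemma}

\begin{theorem}[Competitive overflow]\label{thm:main}
For every integer $m\ge1$ and every instance, this deterministic online algorithm
meets all deadlines, and its load satisfies
\[
\int\big(L(t)-1010\,m\big)_+\,dt\le12\,\Phi(m).
\]
In particular, it uses at most $1010m$ machines whenever $m\ge m^\star$.
\end{theorem}
\begin{proof}
Deadlines are met by Proposition~\ref{prop:correct} and Lemma~\ref{lem:loose}.
Every schedule runs the rigid jobs throughout their windows, so their load
$L_{\rm rigid}$ satisfies $\int(L_{\rm rigid}-m)_+\le\Phi$. The accepted jobs use
at most $9m$ machines. Writing $L_{\rm rej}$ for the load of the rejected jobs, we
have
\[
(L-1010m)_+\le(L_{\rm rigid}-m)_++(L_{\rm tight}-1000m)_++L_{\rm rej}.
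\]
The three integrals are at most $\Phi$, $10\Phi$ and $\Phi$. If $\Phi=0$, then
$L\le1010m$ almost everywhere, and hence everywhere because $L$ is a step
function.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Machine Minimization with Unknown Optimum}
\begin{corollary}[Constant competitive ratio]\label{cor:main}
There is a deterministic $4040$-competitive algorithm for online preemptive
machine minimization.
\end{corollary}
\begin{proof}
When job $j$ arrives, compute the optimum $m_j$ of the jobs revealed so far, by
maximum flow computations, and put $j$ in pool $i=\lceil\log_2m_j\rceil$. The jobs
of pool $i$ fit on $2^i$ machines, since they were all revealed by the time the
last of them arrived. Run the algorithm of Theorem~\ref{thm:main} on pool $i$ with
$m=2^i$. The largest index $i^\star$ in use has $2^{i^\star}<2m^\star$, so the
total number of machines is at most
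$1010\sum_{i\le i^\star}2^i<4040\,m^\star$.
\end{proof}

\subsection{Parallel and Rate-Limited Jobs}
Suppose that job $j$ has an amount of work $w_j$ and may use up to $k_j$ machines
at once, with linear speed-up. This also models electrical loads that have a
deadline and a maximum charging rate, when the goal is to minimize the peak power.
In that setting $m^\star$ grows as the unit of power is refined, so a ratio that
depends on $m^\star$ gives no uniform guarantee.

\begin{corollary}[Parallel jobs]\label{cor:parallel}
Theorem~\ref{thm:main} and Corollary~\ref{cor:main} hold, with the same constants,
for jobs with arbitrary integer limits $k_j\ge1$.
\end{corollary}
\begin{proof}
Replace $j$ by $k_j$ ordinary jobs with window $I_j$ and processing time
$w_j/k_j$. A rate $x_j\le k_j$ can be divided equally among the copies, and the
rates of the copies can be added. Both operations preserve the load, so $\Phi$ is
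unchanged and a schedule of the copies is a schedule of the original jobs.
\end{proof}

\section{Conclusion}\label{sec:ccl}
Online machine minimization admits a constant competitive ratio for arbitrary
overlapping windows. The proof treats laxity as a flow and overloads as cuts. When
jobs are ordered by laxity, the cost of the overlaps is bounded by the total
variation of the cut, which the cut itself can pay for.

Two questions remain. The best constant lies between $5/4$ and $4040$. Also, the
algorithm of Theorem~\ref{thm:main} depends on $m$, and we do not know whether a
single online schedule can have such an overflow guarantee for all $m$ at once.

\appendix

\section{Cut Inequality for Tight Jobs}\label{app:cut}
We use the following form of the rising sun lemma of F.~Riesz.

\begin{lemma}[Enlargement of a set]\label{lem:enlarge}
Let $T$ be a finite union of bounded intervals and let $\gamma\ge1$. There is a
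bounded set $T_\gamma$ with $|T_\gamma|\le2\gamma|T|$ such that, for every interval
$I$,
\[
|T_\gamma\cap I|\ge\min\big(|I|,\gamma|T\cap I|\big).
\]
\end{lemma}
\begin{proof}
Consider an initially empty reservoir that is filled at rate $\gamma$ during $T$.
It is drained at rate $1$ on the set $T^+$ of times that lie in $T$ or at which it
is nonempty. Then $|T^+|=\gamma|T|$. If $s\notin T^+$, the reservoir is empty at
$s$, so $|T^+\cap[r,s]|\ge\gamma|T\cap[r,s]|$ for every $r\le s$.

Reversing time gives a set $T^-$ with $|T^-|=\gamma|T|$, such that
$|T^-\cap[s,d]|\ge\gamma|T\cap[s,d]|$ whenever $s\notin T^-$ and $d\ge s$. Let
$T_\gamma=T^+\cup T^-$. Either $I\subseteq T_\gamma$, or $I$ contains a point
$s\notin T_\gamma$. In the second case we split $I$ at $s$ and add the two
inequalities.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tightcut}]
Let $z_j=|T\cap I_j|$, $X=\sum_{j\in S}z_j$ and $\Gamma=2^{16}$. Applying
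Lemma~\ref{lem:cut} to $T_\gamma$ gives, for every $\gamma\ge1$,
\begin{equation}\label{eq:gamma}
\sum_{j\in S}\big(\min(|I_j|,\gamma z_j)-\ell_j\big)_+\le2\gamma m|T|+\Phi .
\end{equation}
We integrate this against $\gamma^{-2}d\gamma$ over $[1,\Gamma]$. The right-hand
side gives at most $2m|T|\ln\Gamma+\Phi$.

For the left-hand side, let $y_j=\max(z_j,\frac32\ell_j)$. Since $j$ is tight,
$y_j\le|I_j|$. When $\gamma z_j\ge y_j$, the term of $j$ in \eqref{eq:gamma} is at
least $y_j-\ell_j\ge y_j/3$. If $\Gamma z_j\ge y_j$, its integral is therefore at
least
\[
\int_{y_j/z_j}^{\Gamma}\frac{y_j}{3\gamma^2}\,d\gamma
=\frac{z_j}3-\frac{y_j}{3\Gamma}.
\]
If $\Gamma z_j<y_j$, the last expression is negative and is still a lower bound.
Using $y_j\le z_j+\frac32\ell_j$ and summing over $S$, we get
\[
\frac{\Gamma-1}{3\Gamma}\,X-\frac{\ell(S)}{2\Gamma}\le2m|T|\ln\Gamma+\Phi .
\]
We multiply by $3\Gamma/(\Gamma-1)<3.001$ and conclude with $2\ln\Gamma<22.2$ and
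$2(\Gamma-1)/3=43690$.
\end{proof}

\section{Analysis of Algorithm~\ref{alg:tight}}
We first show that the algorithm defines a schedule, and then construct the cut of
Proposition~\ref{prop:cert}.

\subsection{Correctness of the Schedule}\label{app:correct}
\begin{proposition}[Termination and correctness]\label{prop:correct}
The decisions of Algorithm~\ref{alg:tight} are step functions of time with
$O(N^2)$ jump times, and every tight job meets its deadline.
\end{proposition}
\begin{proof}
Call \emph{event} a release date, a deadline, the first time a counter
$u_j(h,\cdot)$ with $0\le h\le N$ reaches its budget, or the first time
$|B\cap[r_j,t)|$ reaches $\ell_j/2$. All these quantities are continuous and
nondecreasing in $t$. The decision taken at one event therefore remains valid
until the next one, which comes strictly later. There are $O(N^2)$ events, so this
defines the marks and the decisions at all times.

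Let $j$ have class $c$, and let $W_h$ be the set of times $t\in I_j$ at which $j$
is unmarked and $H_c(t)=h$. By (P2), every $t\in W_h$ satisfies
$|W_h\cap[r_j,t)|\le u_j(h,t)<b_c$. Hence $|W_h|\le b_c$. Outside $B$ we have
$H_c\le\mu-1$, so $j$ waits there for at most $\mu b_c\le\ell_j/2$. Inside $B$ it
waits for at most $\ell_j/2$, by line 11. It is thus run for at least
$|I_j|-\ell_j=p_j$.
\end{proof}

\subsection{Construction of the Cut}\label{app:cert}
The following lemma carries out the step for one class.

\begin{lemma}[Replacing the marks of one class]\label{lem:class}
Let $c$ be a class and $g$ an integer-valued step function. There is a set $S$ of
jobs of class $c$ such that the sets
\[
U=\{t:H_c(t)\ge g(t)\}\qquad\text{and}\qquad
U'=\{t:H_{c-1}(t)+8a_S(t)\ge g(t)\}
\]
satisfy $U\subseteq U'$ and
\[
b_c|S|\le2\,|U'\setminus U|+2b_c\TV(g).
\]
\end{lemma}
\begin{proof}
All jobs in this proof have class $c$. Write $n=n_c$ and $\nu=g-H_{c-1}$, so that
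$U=\{n\ge\nu\}$ and $U'=\{8a_S\ge\nu\}$. Define
\[
Q=\{t:1\le\nu(t)\le2n(t)\},\qquad q(t)=\lceil\nu(t)/4\rceil\ \text{ for }t\in Q .
\]
For $t\in Q$ we have $4q(t)-3\le\nu(t)\le4q(t)$. Since $n(t)$ is an integer, it
follows that
\begin{equation}\label{eq:n}
n(t)\ge2q(t)-1\ge q(t).
\end{equation}
Let $r(t)$ be the release date of the $q(t)$-th oldest job alive at $t$, and let
$J_t=[r(t),t]$. That job is saturated at some level by (P1), so $|J_t|\ge b_c$.

\medskip\noindent\textbf{Choice of $S$.}
Repeatedly choose a time $s\in Q$ that maximizes $q(s)$ among the times whose
interval $J_s$ is disjoint from all intervals chosen before. The intervals have
length at least $b_c$ and lie in a bounded range, so this stops with a finite set
$P\subseteq Q$. For every $t\in Q$, the first chosen interval $J_s$ that meets
$J_t$ has $q(s)\ge q(t)$, because $t$ was still a candidate when $s$ was chosen.

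For each $s\in P$, put into $S$ the $q(s)$ oldest jobs alive at $s$, and also the
$q(s)$ jobs alive at $s$ that have the latest deadlines. These jobs exist by
\eqref{eq:n}. We have
\begin{equation}\label{eq:S}
|S|\le2\sum_{s\in P}q(s),\qquad\text{and}\qquad
a_S\ge q(s)\ \text{ on }J_s\ \text{ for all }s\in P,
\end{equation}
since the $q(s)$ oldest jobs alive at $s$ are alive throughout $J_s$.

\medskip\noindent\textbf{Covering $Q$.}
Let $t\in Q$, and take $s\in P$ with $J_s\cap J_t\ne\emptyset$ and $q(s)\ge q(t)$.
We show that $a_S(t)\ge q(t)$. If $t\in J_s$, this follows from \eqref{eq:S}.
Otherwise $r(t)\le s<t$, so the $q(t)$ oldest jobs alive at $t$ are also alive at
$s$. At least $q(t)$ jobs alive at $s$ thus have a deadline after $t$. In
particular, the $q(t)$ jobs alive at $s$ with the latest deadlines are alive at
$t$, and they belong to $S$.

In both cases $8a_S(t)\ge\nu(t)$, so $Q\subseteq U'$. A time of $U$ either lies in
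$Q$ or has $\nu\le0$. Hence $U\subseteq U'$.

\medskip\noindent\textbf{Paying for $S$.}
Fix $s\in P$, and write $q=q(s)$ and $D=H_{c-1}(s)$. There are two cases.
\begin{enumerate}
\item \emph{Some $t\in J_s$ has $|g(t)-g(s)|\ge q$.} Then the variation of $g$ on
$J_s$ is at least $q$.
\item \emph{Every $t\in J_s$ has $|g(t)-g(s)|\le q-1$.} Let
\[
W=\{t\in J_s:\ D+q-1\le H_c(t)\le D+2q-2\}.
\]
For $q\le i\le2q-1$, by \eqref{eq:n} and (P1), the $i$-th oldest job alive at $s$
is saturated at level $D+i-1$. It was released no earlier than $r(s)$. So $H_c$
takes each of these $q$ values on a subset of $J_s$ of measure at least $b_c$, and
$|W|\ge qb_c$.

We claim that $W\subseteq U'\setminus U$. Let $t\in W$ and
$\delta=g(t)-H_c(t)$. Since $D+4q-3\le g(s)\le D+4q$, we have
\begin{align*}
\delta&\ge(D+4q-3)-(q-1)-(D+2q-2)=q,\\
\delta&\le(D+4q)+(q-1)-(D+q-1)=4q .
\end{align*}
As $\delta\ge1$, we have $t\notin U$. Moreover $\nu(t)=\delta+n(t)$. If
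$n(t)\ge\delta$, then $t\in Q\subseteq U'$. Otherwise
$\nu(t)<2\delta\le8q\le8a_S(t)$ by \eqref{eq:S}, and again $t\in U'$. This proves
the claim, so $|J_s\cap(U'\setminus U)|\ge qb_c$.
\end{enumerate}
The intervals $J_s$, for $s\in P$, are pairwise disjoint. Summing over them gives
\[
b_c\sum_{s\in P}q(s)\le|U'\setminus U|+b_c\TV(g),
\]
and the lemma follows from \eqref{eq:S}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cert}]
We may assume that there is a tight job. Let $c_0$ and $c_1$ be the smallest and
largest classes that occur. For $c=c_1,c_1-1,\dots,c_0$, let $S_c$ be given by
Lemma~\ref{lem:class} for the threshold
\[
g_c=\mu-8\sum_{c'>c}a_{S_{c'}} .
\]
We use the same formula for $g_{c_0-1}$. Set $S=\bigcup_cS_c$ and
$U_c=\{t:H_c(t)\ge g_c(t)\}$. Since $g_{c-1}=g_c-8a_{S_c}$, the sets $U$ and $U'$
of the lemma are $U_c$ and $U_{c-1}$. As $H_{c_1}=H$ and $H_{c_0-1}=0$, we obtain
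\[
B=U_{c_1}\subseteq U_{c_1-1}\subseteq\dots\subseteq U_{c_0-1}
=\{t:8a_S(t)\ge\mu\}=T .
\]
The sets $U_{c-1}\setminus U_c$ are thus disjoint subsets of $T$.

Each window has two endpoints, so $\TV(g_c)\le16\sum_{c'>c}|S_{c'}|$. Let
$Z=\sum_cb_c|S_c|$. We sum the inequality of Lemma~\ref{lem:class} over $c$, and
use $\sum_{c<c'}b_c\le b_{c'}/64$:
\[
Z\le2|T|+32\sum_{c'}|S_{c'}|\sum_{c<c'}b_c\le2|T|+\frac Z2 .
\]
Hence $Z\le4|T|$. A job of class $c$ has $\ell_j<65^{c+1}=130\mu b_c$, so
$\ell(S)\le130\mu Z\le520\mu|T|$.
\end{proof}

\section{Analysis for Loose Jobs}\label{app:loose}
The first part of Lemma~\ref{lem:loose} is a variant of a result of \citet{chen}.
We prove it by the busy-window argument of \citet{baker}.

\begin{proof}[Proof of Lemma~\ref{lem:loose}]
\textbf{Accepted jobs.}
Let $k=3m$. The accepted jobs are $k$-sparse, and EDF uses $3k$ machines, with
ties broken by age. Suppose that job $j$ is unfinished at $d=d_j$. Delete all jobs
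of lower priority than $j$, which does not affect the others.

Call a time \emph{busy} if all $3k$ machines are in use, and let $\beta(s,s')$ be
the measure of the busy times in $[s,s']$. At a time that is not busy, every
released and unfinished job is run. Therefore
$\beta(r_j,d)>\ell_j\ge\frac23(d-r_j)$.

Let $a\le r_j$ be the earliest time with $\beta(a,d)\ge\frac23(d-a)$. By
minimality, $\beta(s,a)<\frac23(a-s)$ for all $s<a$. In particular the times just
before $a$ are not busy, so fewer than $3k$ jobs are released before $a$ and
unfinished at $a$. Such a job $i$ has been run for more than $(a-r_i)/3$. Its
remaining work is thus less than $(d_i-a)/3\le(d-a)/3$.

The jobs released at or after $a$ have total work at most $k(d-a)$, by sparsity.
The work done in $[a,d]$ is therefore less than $2k(d-a)$. But it is at least
$3k\,\beta(a,d)\ge2k(d-a)$, a contradiction.

\medskip\noindent\textbf{Rejected jobs.}
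For each rejected job $j$, there is an interval $K_j\supseteq I_j$ such that the
accepted jobs with windows in $K_j$ have total work more than
$3m|K_j|-p_j\ge2m|K_j|$. Let $T$ be the union of these intervals. Take a minimal
subfamily that covers $T$ and order it from left to right. Its odd-numbered
members are pairwise disjoint, and so are its even-numbered members. One of these
two families has total length at least $|T|/2$. The accepted jobs with windows in
$T$ thus have total work at least $m|T|$.

A job with $I_j\subseteq T$ has $|T\cap I_j|-\ell_j=p_j$, and every rejected job
has its window in $T$. If $R$ is the total work of the rejected jobs,
Lemma~\ref{lem:cut} gives $m|T|+R\le m|T|+\Phi$.
\end{proof}

\begin{thebibliography}{9}

\bibitem[Azar and Cohen(2018)]{azar}
Y.~Azar and S.~Cohen.
An improved algorithm for online machine minimization.
\emph{Operations Research Letters}, 46(1), 2018.

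\bibitem[Baker(2003)]{baker}
T.~P. Baker.
Multiprocessor EDF and deadline monotonic schedulability analysis.
In \emph{Proc.\ IEEE Real-Time Systems Symposium}, 2003.

\bibitem[Chen et~al.(2018)]{chen}
L.~Chen, N.~Megow, and K.~Schewior.
An $O(\log m)$-competitive algorithm for online machine minimization.
\emph{SIAM Journal on Computing}, 47(6), 2018. Preliminary version in SODA 2016.

\bibitem[Dertouzos and Mok(1989)]{dertouzos}
M.~L. Dertouzos and A.~K. Mok.
Multiprocessor on-line scheduling of hard-real-time tasks.
\emph{IEEE Transactions on Software Engineering}, 15(12), 1989.

\bibitem[Horn(1974)]{horn}
W.~A. Horn.
Some simple scheduling algorithms.
\emph{Naval Research Logistics Quarterly}, 21(1), 1974.

\bibitem[Im et~al.(2017)]{im}
S.~Im, B.~Moseley, K.~Pruhs, and C.~Stein.
An $O(\log\log m)$-competitive algorithm for online machine minimization.
In \emph{Proc.\ IEEE Real-Time Systems Symposium}, 2017.

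\bibitem[Mairal et~al.(2011)]{mairal}
J.~Mairal, R.~Jenatton, G.~Obozinski, and F.~Bach.
Convex and network flow optimization for structured sparsity.
\emph{Journal of Machine Learning Research}, 12, 2011.

\bibitem[Phillips et~al.(2002)]{phillips}
C.~A. Phillips, C.~Stein, E.~Torng, and J.~Wein.
Optimal time-critical scheduling via resource augmentation.
\emph{Algorithmica}, 32(2), 2002. Preliminary version in STOC 1997.

\end{thebibliography}
\end{document}
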